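\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\si}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\KZ}{KZ}
\DeclareMathOperator{\spec}{sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
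\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\title{Modular Harish-Chandra series of finite reductive groups\\ and rational Cherednik algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a finite reductive group in good characteristic $p$, and let $\ell\neq p$ be an odd prime which is very good for $G$. The unipotent characters of $G$ label its simple unipotent modules in characteristic $\ell$. They also label the simple objects in a sum of categories $\cO$ of rational Cherednik algebras. Both sets are partitioned into Harish-Chandra series. We prove that the two partitions coincide when $\ell$ does not divide the order of the Weyl group. In particular, a simple unipotent module is cuspidal if and only if the corresponding Cherednik module is finite-dimensional. The proof is the same for all types. For the remaining very good primes, we describe the series in terms of eigenvalues in generic Hecke algebras.
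\end{abstract}

\section{Introduction}

In characteristic zero, the unipotent representations of a finite reductive group $G$ are organised by Harish-Chandra theory. Each of them occurs in the module induced from a cuspidal representation of a Levi subgroup. Those arising from a given cuspidal representation are labelled by the irreducible characters of a relative Weyl group, and Lusztig \cite{Lu} determined all these series.

Over a field of positive characteristic $\ell$ different from the defining one, the simple modules still fall into series \cite{Hi}. Geck, Hiss and Malle \cite{GHM1,GHM2} began the programme of determining them. The difficulty is that many cuspidal modules do not come from cuspidal characters. For instance, a composition factor of the Steinberg module may be cuspidal. The series are known for general linear groups \cite{DD2}, for classical groups at linear primes \cite{GH}, and for many groups of small rank through their decomposition matrices \cite{DM}.

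Canonical basic sets give a part of the answer. They label the simple modules of the Hecke algebras attached to the ordinary cuspidal pairs \cite{GJ}. For classical groups these are Ariki-Koike algebras of level $2$, and the labels are Uglov bipartitions. Gerber \cite{Ge1} studied how such sets depend on the weight sequence. Gerber, Hiss and Jacon \cite{GHJ} then conjectured that, for unitary groups, the whole crystal of the Fock space governs Harish-Chandra branching. This was proved by Dudas, Varagnolo and Vasserot \cite{DVV1} using categorical actions. They also related the cuspidal modules of unitary groups, for large $\ell$, to a Heisenberg action and to Cherednik algebras. The branching graph in types $B$ and $C$ is studied in \cite{DVV2,DN}. This method needs a tower of groups, so it does not apply to exceptional types.

The category $\cO$ of a rational Cherednik algebra has Harish-Chandra series of its own \cite{BE,LS}, in which the cuspidal objects are the finite-dimensional ones. Much more is known about these \cite{Wi,SV,Lo2,Ge2,LS}. A resemblance between the tables on the two sides has been pointed out, notably by Norton.

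In this paper we show that the two theories agree in all types. Assume that $G$ is defined over $\F_q$ in good characteristic, and that $\ell$ is odd and very good. To a unipotent character $\rho$ correspond a simple module $S_\rho$ in characteristic $\ell$ and a simple module $L_\rho$ over a Cherednik algebra of the relative Weyl group. The parameter of this algebra depends only on the order of $q$ modulo $\ell$. Let $W$ be the Weyl group of the $BN$-pair of $G$. We prove the following (see Theorem \ref{main}).
\begin{itemize}
\item If $\ell$ does not divide $|W|$, then $S_\rho$ and $L_\rho$ belong to series with the same label. In particular, $S_\rho$ is cuspidal if and only if $L_\rho$ is finite-dimensional.
\item For any $\ell$ as above, the series of $S_\rho$ is determined by an explicit linear algebra computation in generic Hecke algebras, and $S_\rho$ is cuspidal whenever $L_\rho$ is finite-dimensional.
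\end{itemize}
To our knowledge, this is the first description of the cuspidal unipotent modules which is valid in all types. It does not determine the decomposition numbers, which remain a major open problem \cite{Ro2}. Indeed, $S_\rho$ and $L_\rho$ have different classes in general (Example \ref{unitary}).

The idea is to record, along with the restriction of a module to a Levi subgroup, the eigenvalues of the intertwining operators acting on it. These eigenvalues are additive on exact sequences, and they detect the series. On both sides, they are specialisations of the same eigenvalues in a generic Hecke algebra. For Cherednik algebras, this is an algebraic counterpart of the monodromy along strata used in \cite{BE,LS}. To compare characteristics $0$ and $\ell$, we adapt an argument of Geck and Rouquier \cite{GR}. This requires a relative version of the good elements of Geck and Michel \cite{GMi}, which we obtain with the gradient flow of He and Nie \cite{HN}.

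\medskip

Section \ref{prelim} states the known results we need and sets up the common labelling. Section \ref{series} treats the Harish-Chandra series of both categories at once. In Section \ref{spectra} we compute them from generic Hecke algebras. Section \ref{shifts} contains the result on Coxeter groups. In Section \ref{comparison} we compare the two characteristics, state Theorem \ref{main}, and apply it to classical and exceptional groups.

\medskip

\textbf{MSC:} 20C33, 20C08, 20C20, 16G99.

\section{Preliminaries}\label{prelim}

\subsection{General notations}

Let $(W,S)$ be a finite Coxeter system, with length function $l$ and real reflection representation $V$. For $J\subseteq S$, let $W_J$ be the parabolic subgroup, $w_J$ its longest element and $\Pi_J$ its set of simple roots. We write
\[ w:J\to J' \quad\text{if}\quad w(\Pi_J)=\Pi_{J'},\qquad\text{and we set}\qquad N_J=\{w\in W \mid w:J\to J\}. \]

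Suppose that $W$ is a Weyl group, and let $L$ be a conjugation invariant function from its reflections to $\Z_{>0}$. The \textit{generic Hecke algebra} $H$ is the $\Z[v^{\pm1}]$-algebra with standard basis $(T_w)_{w\in W}$ and quadratic relations $(T_s-v^{2L(s)})(T_s+1)=0$. Its parabolic subalgebras are denoted by $H_J$. If $w:J\to J'$, then $T_wT_s=T_{wsw^{-1}}T_w$ for all $s\in J$. The algebra $H$ is split semi-simple over $\Q(v)$, with simple modules $E^\chi$ for $\chi\in\Irr(W)$, see \cite[Chapter 9]{GP}. We set
\[ \omega_\chi=\sum_{s\text{ reflection}}L(s)\,\chi(s)/\chi(1). \]

If $t$ is an automorphism of a finite-dimensional vector space over an algebraically closed field $\F$, its \textit{spectrum} $\spec(t)\in\Z[\F^\times]$ is the formal sum of its eigenvalues, counted with multiplicity.

\subsection{Unipotent characters and decomposition matrices}

Let $\bG$ be a connected reductive group in characteristic $p$, let $F$ be the Frobenius map of an $\F_q$-structure, and let $G=\bG^F$. Throughout the paper, we make the following assumption.
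\begin{center}
(A)\quad $p$ is good for $\bG$; the prime $\ell\ne p$ is odd, good for $\bG$, and prime to $|Z(\bG)/Z(\bG)^\circ|$.
\end{center}
This assumption is inherited by Levi subgroups. Let $d$ be the order of $q$ modulo $\ell$. Let $(K,R,k)$ be a sufficiently large $\ell$-modular system with $k$ algebraically closed. We fix a square root $q^{1/2}\in R$ whose image in $k$ has order $2d$.

Let $(W,S)$ be the Weyl group of the $BN$-pair of $G$, with representatives $\dot w\in G$. For $J\subseteq S$, let $M_J$ be the standard Levi subgroup. Let $e_J\in RG$ be the averaging idempotent of the unipotent radical of the standard parabolic subgroup. Harish-Chandra restriction and induction are
\[ \Res_JY=e_JY \qquad\text{and}\qquad \Ind_JX=RGe_J\otimes_{RM_J}X. \]
They are exact, biadjoint and transitive, they preserve the sums of unipotent blocks, and they satisfy the Mackey formula \cite{DF,DD1}. If $w:J\to J'$, then right multiplication by $e_{J'}\dot we_J$ is a bijection $RGe_{J'}\to RGe_J$ \cite{DD1,HL}.

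Let $\cU_J$ be the set of unipotent characters of $M_J$, and let $\cU=\cU_S$. An element $w:J\to J'$ gives a bijection $\si\mapsto w\si$ from $\cU_J$ to $\cU_{J'}$. We then say that $(J,\si)$ and $(J',w\si)$ are \textit{conjugate}. The \textit{height} of $\si$ is $\hgt(\si)=a_\si+A_\si$, the sum of the valuation and the degree of its degree polynomial.

\begin{thm}[Lusztig \cite{Lu}, see also {\cite[\S3.2]{GMa}}]\label{lusztig}
Let $\fc=(J_0,\la)$, where $\la\in\cU_{J_0}$ is cuspidal.
\begin{enumerate}
\item The pair $\fc$ is conjugate only to itself. The group $W^\fc=N_{J_0}$ is a Weyl group, with Coxeter generators $w_{J_0\cup\{s\}}w_{J_0}$ for $s\in S\setminus J_0$.
\item There is a function $L$ on $W^\fc$, with generic Hecke algebra $H^\fc$, such that
\[ Y\longmapsto\Hom_{M_{J_0}}(\la,e_{J_0}Y) \]
is an equivalence from the $KG$-modules whose constituents lie in the series of $\fc$ to the modules over the specialisation of $H^\fc$ at $v=q^{1/2}$. The element $T_w$ acts by $f\mapsto e_{J_0}\dot w\circ f\circ u_w$, where $u_w$ is an intertwiner of $\la$ which does not depend on $Y$.
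\item For $J\supseteq J_0$, the same holds for $M_J$ and the parabolic subalgebra attached to $J\setminus J_0$.
\end{enumerate}
\end{thm}

We identify a subset $J\supseteq J_0$ with the corresponding set of generators of $W^\fc$. By (1), any $w:J\to J'$ lies in $W^\fc$, and this notation has the same meaning in $W$ and in $W^\fc$. We obtain a labelling
\[ \cU_J=\bigsqcup_{\fc=(J_0,\la),\ J_0\subseteq J}\Irr(W^\fc_J), \]
which is compatible with conjugation. It depends on the sign of $q^{1/2}$ only for a few characters in types $E_7$ and $E_8$. The formula for the degrees in terms of Schur elements \cite[\S9.4]{GP} shows that, if $\si$ has label $\psi\in\Irr(W^\fc_J)$, then
\begin{equation}\label{height}
\hgt(\si)=(\text{a constant depending on $\fc$ and $J$})-\omega_\psi .
\end{equation}

\begin{thm}[Brunat, Dudas and Taylor \cite{BDT}]\label{bdt}
The simple modules in the unipotent blocks of $kM_J$ can be labelled $S_\si$, $\si\in\cU_J$, in the following way. The reduction of $\si$ contains $S_\si$ once. If $S_\tau$ is another composition factor, then the unipotent support of $\si$ lies in the boundary of that of $\tau$.
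\end{thm}

In the last case we have $a_\tau<a_\si$ and $A_\tau<A_\si$, so that $\hgt(\tau)<\hgt(\si)$. The labelling is unique, hence compatible with conjugation. This theorem is the only place where $p$ needs to be good.

\subsection{Rational Cherednik algebras}\label{cherednik}

Fix $\fc$. Consider the rational Cherednik algebra of $W^\fc$ over $\C$, for the reflection representation and the parameter
\[ c_s=-L(s)/d. \]
We normalise it so that the Euler element acts on the lowest weight space of the standard module $\Delta(\chi)$ by $\omega_\chi/d$ plus a constant. Let $\cO(W^\fc)$ be its category $\cO$, with simple objects $L(\chi)$ and projective covers $P(\chi)$. The same notation applies to parabolic subgroups. Set $\xi_0=e^{i\pi/d}$. We use the following facts.

\begin{itemize}
\item[(O1)] The category is a highest weight category, and $P(\chi)$ has a standard filtration in which $\Delta(\chi')$ occurs $[\Delta(\chi'):L(\chi)]$ times. The module $\Delta(\chi)$ contains $L(\chi)$ once, and its other composition factors $L(\chi')$ satisfy $\omega_{\chi'}>\omega_\chi$ \cite{GGOR}.

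\item[(O2)] There is an exact functor $\KZ$ to the modules over the specialisation of $H^\fc$ at $v=\xi_0$. It is fully faithful on projectives. Deforming $1/d$ to $1/d+h$, the module $\KZ(P(\chi))$ lifts to a module over $\C[[h]]\otimes H^\fc$, where $v=\xi_0e^{i\pi h}$. This lift is free over $\C[[h]]$, and its generic fibre contains $E^{\chi'}$ exactly $[\Delta(\chi'):L(\chi)]$ times. The construction is compatible with isomorphisms of Coxeter systems preserving $L$. See \cite[\S\S5,6]{GGOR} and \cite[\S5.2]{Ro1}.

\item[(O3)] There are exact, biadjoint and transitive functors $\Res_J$ and $\Ind_J$ between $\cO(W^\fc)$ and $\cO(W^\fc_J)$. On the classes of standard modules, they are given by restriction and induction of characters. The functor $\KZ$ intertwines them with restriction and induction for Hecke algebras. A simple module is finite-dimensional if and only if all its proper restrictions vanish. See \cite[\S3]{BE}, \cite[\S2]{Sh} and \cite{Lo1}.
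\end{itemize}
Some conventions replace $\xi_0$ by its inverse. Only the order of $\xi_0$ will matter.

We now set $\cO_J=\bigoplus_{\fc}\cO(W^\fc_J)$, where the sum is over the pairs $\fc=(J_0,\la)$ with $J_0\subseteq J$. The standard and simple objects of $\cO_J$ are labelled by $\cU_J$, and we denote them by $\Delta_\si$ and $L_\si$. The functor $\Res_J$ is defined to be zero on the summands with $J_0\not\subseteq J$.

Our question is how the restrictions of $S_\rho$ compare with those of $L_\rho$, for $\rho\in\cU$.

\section{Harish-Chandra series in a common setting}\label{series}

In this section and the next one, $\cC_J$ denotes one of the following categories, and $\cC=\cC_S$.
\begin{itemize}
\item[(G)] The finite-dimensional modules in the unipotent blocks of $kM_J$. We set $\F=k$ and $X_\si=S_\si$. We write $[\si]$ for the class of the reduction of $\si$.
\item[(O)] The category $\cO_J$. We set $\F=\C$, $X_\si=L_\si$ and $[\si]=[\Delta_\si]$.
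\end{itemize}
By Theorem \ref{bdt}, (O1) and \eqref{height}, we have in both cases
\begin{equation}\label{triangular}
[\si]\in[X_\si]+\sum_{\hgt(\tau)<\hgt(\si)}\Z_{\geq0}\,[X_\tau].
\end{equation}
Hence both Grothendieck groups of $\cC$ are identified with $\Z\cU$.

\subsection{Intertwining operators}

For $\si\in\cU_J$, let $P_\si$ be the projective cover of $X_\si$, and let $Q_\si=\Ind_JP_\si$. This is a projective object of $\cC$. For $Y\in\cC$, we set
\[ Y_\si=\Hom(Q_\si,Y)=\Hom(P_\si,\Res_JY). \]

In case (O), we identify projective objects with their images under $\KZ$. Then $Q_\si=H^\fc\otimes_{H^\fc_J}P_\si$, where $\fc$ is the pair under $\si$ and the algebras are specialised at $\xi_0$. In this case, double cosets and lengths are taken in $W^\fc$. In case (G), we write $1\otimes p$ for $e_J\otimes p\in Q_\si$.

For $w:J\to J'$, set $\sT_w=e_{J'}\dot we_J$ in case (G), and $\sT_w=T_w$ in case (O). Conjugation by $\dot w$, respectively $T_w$, gives an isomorphism $a\mapsto{}^wa$ between the algebras attached to $J$ and $J'$. Let $\si\in\cU_J$ and $\si'\in\cU_{J'}$. A linear map $\ph:P_{\si'}\to P_\si$ is called \textit{$w$-semilinear} if $\ph({}^wa\,p)=a\,\ph(p)$ for all $a$ and $p$. It defines a morphism
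\[ [w,\ph]:Q_{\si'}\longrightarrow Q_\si,\qquad 1\otimes p\longmapsto\sT_w\otimes\ph(p). \]
A bijective $\ph$ exists if and only if $\si'=w\si$, and $[w,\ph]$ is then an isomorphism.

\begin{lem}\label{mackey}
We have $\Hom(Q_{\si'},Q_\si)=\bigoplus_x\Hom_x$, where $x$ runs over the minimal length representatives of the $(W_{J'},W_J)$-double cosets, and the following hold.
\begin{enumerate}
\item Each element of $\Hom_x$ factors through a direct sum of objects $Q_\tau$ with $\tau\in\cU_I$, where $I=J\cap x^{-1}J'x$.
\item If $x:J\to J'$, then $\Hom_x$ consists of the maps $[x,\ph]$.
\end{enumerate}
\end{lem}

\begin{proof}
The Mackey formula for the group, or for the Hecke algebra, decomposes $\Res_{J'}Q_\si$ as a direct sum indexed by $x$. The summand of index $x$ is induced from $xIx^{-1}$ to $J'$, starting from the twist by $x$ of the restriction of $P_\si$ to $I$. Let $\Hom_x$ be the space of maps sending $1\otimes P_{\si'}$ into this summand.

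By adjunction, such a map factors through the result of applying $\Ind_{J'}$ to the summand. This object is isomorphic to $\Ind_I$ of the restriction of $P_\si$ to $I$. That restriction is a projective object of $\cC_I$, which proves (1). If $x:J\to J'$, the summand is $\sT_x\otimes P_\si$, which proves (2).
\end{proof}

The next lemma is classical in case (G) \cite{Hi,GHM2}, and known in case (O) \cite{LS}. We include a proof which covers both.

\begin{lem}\label{support}
Let $Y\in\cC$ be simple, and let $J$ be minimal with $\Res_JY\neq0$. Choose $\si\in\cU_J$ with $Y_\si\neq0$.
\begin{enumerate}
\item Let $x:J\to J'$ and $f\in Y_\si$. If $\ph$ is not bijective, then $f\circ[x,\ph]=0$.
\item Let $|J'|\leq|J|$ and $\si'\in\cU_{J'}$. Then $Y_{\si'}\neq0$ if and only if $(J',\si')$ is conjugate to $(J,\si)$.
\end{enumerate}
\end{lem}

\begin{proof}
Set $P=\bigoplus_{\tau\in\cU_J}P_\tau$ and $Q=\Ind_JP$. Then $\Hom(Q,Y)$ is a simple $\End(Q)$-module. By Lemma \ref{mackey} and the minimality of $J$, the algebra $\End(Q)$ acts on it through the span of the maps $[n,\ph]$ with $n\in N_J$.

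Consider the subspace killed by all $[1,\ph]$ with $\ph$ in the radical of $\End(P)$. It is non-zero. It is stable under all $[n,\ph]$, because semilinear automorphisms of $P$ normalise this radical. Hence it is the whole of $\Hom(Q,Y)$.

Now a non-bijective $x$-semilinear map $\ph$ can be written $\ph_1\ph_0$, where $\ph_0$ is a semilinear bijection and $\ph_1$ is a radical morphism in $\cC_J$. Since $[x,\ph]=[1,\ph_1]\circ[x,\ph_0]$, we get (1).

For (2), conjugate pairs give isomorphic objects $Q_\si$. Conversely, let $f\in Y_\si$ and $f'\in Y_{\si'}$ be non-zero. Then $f$ is surjective, so $f'=f\circ g$ for some $g:Q_{\si'}\to Q_\si$. Some component $g_x\in\Hom_x$ satisfies $f\circ g_x\ne0$. By minimality, $J\cap x^{-1}J'x=J$. As $|J'|\le|J|$, this gives $x:J\to J'$. By (1), we have $g_x=[x,\ph]$ with $\ph$ bijective, so $\si'=x\si$.
\end{proof}

\begin{defi}
The conjugacy class of $(J,\si)$ is the \textit{series} of $Y$. We say that $Y$ is \textit{cuspidal} if $J=S$.
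\end{defi}

Equivalently, $X_\si$ is cuspidal and $Y$ is a quotient of $\Ind_JX_\si$. In case (O), cuspidal means finite-dimensional.

\subsection{Detecting the series}

Let $\si\in\cU_J$ and $n\in N_J$. Let $m=m(n,\si)$ be the least positive integer with $n^m\si=\si$. Choose an automorphism $\ph$ of $P_\si$ which is semilinear for the $m$-th power of $a\mapsto{}^na$. We take it to be the reduction of such an automorphism of the lift of $P_\si$. This is the projective lift over $R$ in case (G), and the lift of (O2) in case (O). Define
\[ t_{n,\si}:Q_\si\longrightarrow Q_\si,\qquad 1\otimes p\longmapsto\sT_n^{\,m}\otimes\ph(p). \]
This automorphism acts on $Y_\si$ by precomposition. Since $Y\mapsto Y_\si$ is exact, we obtain a homomorphism
\[ \mu_{n,\si}:\Z\cU\longrightarrow\Z[\F^\times],\qquad [Y]\longmapsto\spec(t_{n,\si}\mid Y_\si). \]

\begin{lem}\label{span}
Let $Y^1,\dots,Y^r$ be the simple objects in the series of $(J,\si)$. The operators $t_{n,\si}$, for $n\in N_J$ fixing $\si$, span $\prod_{j}\End_\F(Y^j_\si)$.
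\end{lem}

\begin{proof}
Since $Q_\si$ is projective and the $Y^j$ are distinct simple objects, $\End(Q_\si)$ maps onto this product. By Lemmas \ref{mackey} and \ref{support}, only the maps $[n,\ph]$ with $n\si=\si$ and $\ph$ bijective can act non-trivially. The ring $\End(P_\si)$ is local. So, up to a scalar, two such $\ph$ differ by a non-bijective map. Hence $[n,\ph]$ acts as a multiple of $t_{n,\si}$.
\end{proof}

We now number all the conjugacy classes of pairs $(J,\si)$, cuspidal or not, as $\pi_1,\dots,\pi_N$. We require that $|J|$ weakly increases and that, for equal $|J|$, the height of $\si$ weakly decreases. This numbering is the same in both cases. Set
\[ \cK_i(\cC)=\text{the $\Z$-span of the $[Y]$, for $Y$ simple with series $\pi_j$, $j\geq i$}. \]

\begin{prop}\label{detect}
An element $x\in\cK_i(\cC)$ lies in $\cK_{i+1}(\cC)$ if and only if $\mu_{n,\si}(x)=0$ for all $(J,\si)\in\pi_i$ and all $n\in N_J$.
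\end{prop}

\begin{proof}
Write $x=\sum x_Y[Y]$, and let $(J,\si)\in\pi_i$. By Lemma \ref{support}, we have $Y_\si=0$ when $Y$ has series $\pi_j$ with $j>i$. Hence
\[ \mu_{n,\si}(x)=\sum_{Y\text{ with series }\pi_i}x_Y\,\spec(t_{n,\si}\mid Y_\si). \]
This gives one implication.

Suppose that these sums vanish, but that the $x_Y$ occurring in them are not all zero. Since $\Z[\F^\times]$ is torsion-free, we may divide these integers by their greatest common divisor. Applying the natural map $\Z[\F^\times]\to\F$ gives $\sum x_Y\tr(t_{n,\si}\mid Y_\si)=0$ for all $n$. By Lemma \ref{span}, each $x_Y$ is zero in $\F$. This is impossible for coprime integers.
\end{proof}

\section{Series from generic Hecke algebras}\label{spectra}

\subsection{Generic spectra}

Let $\cA$ be the integral closure of $\Z[v^{\pm1}]$ in an algebraic closure of $\Q(v)$. In this subsection, Hecke modules are taken over this algebraic closure.

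Let $\si\in\cU_J$ have label $\psi\in\Irr(W^\fc_J)$. Let $n\in N_J$ have order $o$, and set $m=m(n,\si)$. Choose an automorphism $\iota$ of $E^\psi$ with
\[ \iota\,T_s=T_{n^msn^{-m}}\,\iota\quad(s\in J),\qquad \iota^{\,o}=1. \]
By Schur's lemma, it exists and is unique up to a root of unity. For $\chi\in\Irr(W^\fc)$, consider the operator
\[ \Theta_{n,\si}:f\longmapsto T_n^{\,m}\circ f\circ\iota^{-1}\qquad\text{on}\quad\Hom_{H^\fc_J}(E^\psi,E^\chi). \]
We have $\Theta_{n,\si}^{\,o}(f)=T_n^{\,mo}\circ f$. Therefore
\begin{equation}\label{roots}
\text{each eigenvalue of $\Theta_{n,\si}$ is an $o$-th root of an eigenvalue of $T_n^{\,mo}$ on $E^\chi$.}
\end{equation}
In particular, these eigenvalues are units of $\cA$.

Let $\F$ be an algebraically closed field and $\xi\in\F^\times$. Choose a ring homomorphism $\theta:\cA\to\F$ with $\theta(v)=\xi$.

\begin{defi}
The homomorphism $r^\xi_{n,\si}:\Z\cU\to\Z[\F^\times]$ sends the character with label $\chi\in\Irr(W^\fc)$ to the image under $\theta$ of the spectrum of $\Theta_{n,\si}$ on $\Hom_{H^\fc_J}(E^\psi,E^\chi)$. It sends the characters outside the ordinary series of $\fc$ to $0$. We set
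\[ \cK_i^\xi=\bigcap_{j<i}\ \bigcap_{(J,\si)\in\pi_j}\ \bigcap_{n\in N_J}\ker r^\xi_{n,\si}. \]
\end{defi}

The kernels depend only on $\xi$. Indeed, changing $\iota$ multiplies all the eigenvalues by one root of unity. Two choices of $\theta$ differ by an automorphism of $\cA$ over $\Z[v^{\pm1}]$. As $E^\psi$ and $E^\chi$ are defined over $\Q(v)$, such an automorphism only changes $\iota$.

\subsection{Specialisation}

Let $\xi=q^{1/2}\in k$ in case (G), and $\xi=\xi_0\in\C$ in case (O).

\begin{prop}\label{specialise}
Let $\si\in\cU_J$ and $n\in N_J$. There exist $c\in\F^\times$ and endomorphisms $A_\tau$ of the abelian group $\Z[\F^\times]$ such that
\[ \mu_{n,\si}=c\cdot r^\xi_{n,\si}+\sum_{\tau\in\cU_J,\ \hgt(\tau)>\hgt(\si)}A_\tau\circ r^\xi_{n,\tau}. \]
Here $c$ acts on $\Z[\F^\times]$ by translation.
\end{prop}

\begin{proof}
It suffices to prove such a formula on a spanning set of $\Z\cU$, with $c$ and $A_\tau$ independent of the element of this set.

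In case (G), let $\Lambda=R$, and let $Y$ be the reduction of a lattice $\tilde Y$ affording a unipotent character. In case (O), let $\Lambda=\C[[h]]$, let $Y$ be an indecomposable projective, and let $\tilde Y$ be the lift given by (O2). In both cases, the classes $[Y]$ span $\Z\cU$, and the generic fibre of $\tilde Y$ has class $[Y]$.

Let $\tilde P_\si$ be the lift of $P_\si$, and set $Z=\Hom(\tilde P_\si,\Res_J\tilde Y)$. This is a free $\Lambda$-module. It has an automorphism $t:f\mapsto\sT_n^{\,m}\circ f\circ\ph$, where $m=m(n,\si)$.

\medskip
\textit{Step 1. The pair $(Z,t)$ reduces to $(Y_\si,t_{n,\si})$.}
In case (G), this holds because $\tilde P_\si$ is projective. In case (O), the reduction of $Z$ embeds in the space of Hecke module homomorphisms from $P_\si$ to $\Res_JY$. By (O2) and (O3), this space is $Y_\si$. Write $[Y]=\sum_\rho y_\rho[\rho]$. By (O3), the dimension of $Y_\si$ is
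\[ \sum_{\rho,\tau}y_\rho\,\langle\rho|_{W^\fc_J},\tau\rangle\,[\Delta_\tau:L_\si], \]
where we identify characters with their labels. By (O2), this is also the rank of $Z$.

\medskip
\textit{Step 2. The generic fibre.}
Extend scalars to an algebraic closure of the fraction field of $\Lambda$. Let $E^\tau$ be the simple module labelled by $\tau\in\cU_J$. Then $Z$ becomes
\begin{equation}\label{decomposition}
\bigoplus_{\tau\in\cU_J}\Hom(\tilde P_\si,E^\tau)\otimes Z_\tau,\qquad Z_\tau=\Hom(E^\tau,\Res_J\tilde Y).
\end{equation}
The first factor has dimension $[\tau:X_\si]$. By \eqref{triangular}, this is $1$ for $\tau=\si$, and it is $0$ for $\tau\ne\si$ unless $\hgt(\tau)>\hgt(\si)$.

Choose a homomorphism $\tilde\theta$ from $\cA$ to the integral closure of $\Lambda$, sending $v$ to $q^{1/2}$ in case (G) and to $\xi_0e^{i\pi h}$ in case (O). We take $\theta$ to be its reduction. We claim that there is a semilinear automorphism $\iota_\tau$ of $E^\tau$, independent of $Y$, such that the operator
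\[ \Theta_\tau:f\longmapsto\sT_n^{\,m(n,\tau)}\circ f\circ\iota_\tau^{-1} \]
on $Z_\tau$ has as its spectrum the image under $\tilde\theta$ of the generic spectrum of $\Theta_{n,\tau}$ on $[Y]$.

In case (O), this is the definition. In case (G), let $\fc=(J_0,\la)$ be the pair under $\tau$, and apply the functor of Theorem \ref{lusztig} for $M_J$. It turns $e_J\tilde Y$ into the restriction to $H^\fc_J$ of the Hecke module attached to $\tilde Y$. The element $n$ stabilises both $J$ and $J_0$. So $\dot n$ normalises the unipotent radical of the standard parabolic subgroup of $M_J$ of type $J_0$. Hence $e_J\dot n$ acts on $e_{J_0}\tilde Y$ as $e_{J_0}\dot n$, and induces $T_n$ on the Hecke module.

It remains to note that $H^\fc$ and $H^\fc_J$ stay split semi-simple at $v=q^{1/2}$. Thus their simple modules, the spaces of homomorphisms between them, and the finite order intertwiner $\iota$ all specialise. This proves the claim. In particular, in both cases the spectrum of $\Theta_\tau$ reduces to $r^\xi_{n,\tau}([Y])$.

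\medskip
\textit{Step 3. Conclusion.}
The operator $t$ permutes the summands of \eqref{decomposition} as $n^m$ permutes $\cU_J$. Consider an orbit of length $b$ through $\tau$, and set $e=bm/m(n,\tau)\in\Z$. On the summand of $\tau$, the operator $t^b$ has the form $B\otimes\Theta_\tau^{\,e}$, where $B$ does not depend on $Y$. The eigenvalues of $t$ and of $\Theta_\tau$ are units. Choosing $Y$ with $Z_\tau\ne0$, we see that those of $B$ are units too.

The characteristic polynomial of $t$ on the sum over this orbit is
\[ \prod_{\beta,\gamma}\,(X^b-\beta\gamma^e), \]
where $\beta$ and $\gamma$ run over the eigenvalues of $B$ and $\Theta_\tau$. After reduction, its multiset of roots is an additive function of $r^\xi_{n,\tau}([Y])$. For $\tau=\si$, we have $b=e=1$, and $B$ is a scalar. Summing over the orbits gives the formula.
\end{proof}

\begin{thm}\label{filtration}
In both cases, $\cK_i(\cC)=\cK_i^\xi$ for all $i$.
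\end{thm}

\begin{proof}
Both sides are $\Z\cU$ for $i=1$. Suppose that they agree for $i$. Let $x\in\cK_i^\xi$ and $(J,\si)\in\pi_i$. If $\tau\in\cU_J$ has greater height than $\si$, then $(J,\tau)$ lies in an earlier class, so $r^\xi_{n,\tau}(x)=0$. Proposition \ref{specialise} then gives
\begin{equation}\label{mur}
\mu_{n,\si}(x)=c\cdot r^\xi_{n,\si}(x)\qquad\text{for } x\in\cK_i^\xi,\ (J,\si)\in\pi_i,\ n\in N_J.
\end{equation}
We conclude by Proposition \ref{detect}.
\end{proof}

The labels can be read from this filtration. Fix a total order on $\cU$ refining the order by height. The \textit{leading term} of a non-zero $x=\sum x_\rho[\rho]$ is the largest $\rho$ with $x_\rho\neq0$.

\begin{cor}\label{labels}
The simple object $X_\rho$ has series $\pi_i$ if and only if $i$ is the largest index such that $\rho$ is the leading term of an element of $\cK_i^\xi$.
\end{cor}

\begin{proof}
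By \eqref{triangular}, the leading terms of the non-zero elements in the span of a set of classes $[X_\rho]$ are exactly the labels of this set. Apply this to $\cK_i(\cC)=\cK_i^\xi$.
\end{proof}

\begin{exa}\label{unitary}
Let $G=\mathrm{GU}_3(q)$, and let $\ell>3$ divide $q+1$. Then $\cU=\{1,\la,\mathrm{St}\}$, where $\la$ is cuspidal. The principal series has $W=\{1,s\}$ and $L(s)=3$. The eigenvalues $v^6$ and $-1$ of $T_s$ both specialise to $-1$. So, in both cases, $\cK_2^\xi$ is spanned by $[\la]$ and $[\mathrm{St}]-[1]$. Hence $S_\la$ and $S_{\mathrm{St}}$ are cuspidal, and $L_\la$ and $L_{\mathrm{St}}$ are finite-dimensional. The classes differ, however. We have $[L_{\mathrm{St}}]=[\mathrm{St}]-[1]$, while $[S_{\mathrm{St}}]=[\mathrm{St}]-[1]-2[\la]$ by \cite{OW}.
\end{exa}

\section{Cyclic shifts in normalisers of parabolic subgroups}\label{shifts}

In this section, $W$ is any Weyl group, with generic Hecke algebra $H$. We show that every element of $N_J$ can be moved to one whose eigenvalues are under control.

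\begin{defi}
\begin{enumerate}
\item An element $w\in W$ of order $o$ is \textit{monomial} if all the eigenvalues of $T_w^{\,o}$ on the modules $E^\chi$ are powers of $v$.
\item Let $w\in N_J$ and $w'\in N_{J'}$. We say that $(J',w')$ is a \textit{cyclic shift} of $(J,w)$ if there are $z:J\to J'$ and $y:J'\to J$ such that
\[ w=yz,\qquad w'=zy,\qquad l(w)=l(y)+l(z). \]
\end{enumerate}
\end{defi}

Note that $l(w')\le l(w)$ in (2). For $J=\emptyset$, the next result follows from \cite{GP,GMi}. The proof below is modelled on \cite{HN}.

\begin{prop}\label{monomial}
Let $w\in N_J$. A finite sequence of cyclic shifts takes $(J,w)$ to a pair $(J',w')$ with $w'$ monomial.
\end{prop}

\begin{proof}
We regard roots as linear forms on $V$. Let $E$ be the fixed space of $W_J$. The roots outside $W_J$ cut out hyperplanes of $E$, which we call walls. A point of $E$ is regular if it lies on no wall. Let $\varrho\in V$ be the sum of the positive coroots of $W_J$. It is fixed by $N_J$.

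\medskip
\textit{Step 1. Crossing a wall.}
For regular $e\in E$, let $x_e\in W$ send the fundamental chamber to the chamber containing $e+\eps\varrho$, for small $\eps>0$. Then $x_e:J_e\to J$ for some $J_e\subseteq S$, and $x_{we}=wx_e$. We set $w_e=x_e^{-1}wx_e\in N_{J_e}$. For regular $e$ and $e'$, the length of $x_e^{-1}x_{e'}$ is the number of roots $\al$ with $\al(e)>0>\al(e')$.

Suppose that exactly one wall separates $e$ from $e'$. If it also separates $e$ from $we$, then
\[ w_e=(x_e^{-1}x_{e'})\,(x_{e'}^{-1}wx_e) \]
and the lengths add. If it separates $e$ from $w^{-1}e$, then
\[ w_e=(x_e^{-1}wx_{e'})\,(x_{e'}^{-1}x_e) \]
and the lengths add. In either case, $(J_{e'},w_{e'})$ is a cyclic shift of $(J_e,w_e)$.

\medskip
\textit{Step 2. The flow.}
Decompose $E=E_1\oplus\dots\oplus E_r$, where $w+w^{-1}$ acts on $E_j$ by $2\cos\vartheta_j$ and $0\le\vartheta_1<\dots<\vartheta_r\le\pi$. For $e=\sum e_j$, set
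\[ e(t)=\exp\bigl(t(w+w^{-1})\bigr)e=\sum_j\exp(2t\cos\vartheta_j)\,e_j . \]
The regular points $e$ with $x_e=1$ form a non-empty open subset of $E$. We choose one such that
\begin{itemize}
\item[(a)] $\al(e_j)\neq0$ for every root $\al$ which is non-zero on $E_j$;
\item[(b)] no point $e(t)$ lies on two distinct walls.
\end{itemize}
These conditions exclude a set of measure zero. Each $\al(e(t))$ is an exponential sum, so the curve meets the walls finitely many times.

Suppose that it crosses the wall $E\cap\ker\al$ at a point $u$, with $\al$ passing from positive to negative values. This wall is not $w$-stable, since otherwise $\al(e(t))$ would equal $\exp(\pm2t)\al(e)$. So (b) gives $\al(wu)\neq0$ and $\al(w^{-1}u)\neq0$. The derivative of $\al(e(t))$ at the crossing is $\al(wu)+\al(w^{-1}u)$, and it is at most $0$. Hence one of these two numbers is negative.

By Step 1, each crossing is therefore a cyclic shift. It remains to show that $w_{e(t)}$ is monomial for large $t$.

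\medskip
\textit{Step 3. The limit.}
Set $e_{r+1}=\varrho$ and $\vartheta_{r+1}=0$. For a root $\al$, let $j(\al)$ be the least $j$ with $\al(e_j)\ne0$. For large $t$, a root $\al$ outside $W_J$ has the same sign at $e(t)$ as at $e_{j(\al)}$. After conjugating all the data by $x_{e(t)}$, we may therefore assume that $w_{e(t)}=w$, and that $\sum_j\eps^je_j$ lies in the fundamental chamber for small $\eps>0$.

Choose $z_j\in V\otimes\C$ with real part $e_j$ and $wz_j=e^{i\vartheta_j}z_j$. We take $z_j=e_j$ when $\vartheta_j\in\{0,\pi\}$. By (a), we have $\al(z_j)=0$ for $j<j(\al)$. So, for small $\eps$, the map
\[ \Psi:(s_1,\dots,s_{r+1})\longmapsto\sum_j\eps^js_jz_j \]
sends the torus $(S^1)^{r+1}$ into the complement of the complex reflecting hyperplanes.

Consider the path $\gamma(t)=\Psi(e^{it\vartheta_1},\dots,e^{it\vartheta_{r+1}})$ for $t\in[0,1]$. It joins $\gamma(0)$ to $w\gamma(0)$. For a root $\al$ with $j=j(\al)$, the function $\eps^{-j}\al(\gamma(t))$ tends to $e^{it\vartheta_j}\al(z_j)$ in the $C^1$ topology as $\eps\to0$. This limit turns anticlockwise through the angle $\vartheta_j\le\pi$. Its real parts at the endpoints are $\al(e_j)$ and $\al(we_j)$, which are non-zero by (a) applied to $\al$ and $w^{-1}\al$.

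Thus the real part of $\gamma$ crosses each reflecting hyperplane at most once, and always with the positive orientation. In the usual description of the braid group \cite{De}, the path $\gamma$ therefore represents the reduced positive lift of $w$, whose image in $H$ is $T_w$.

Let $o$ be the order of $w$. The $o$-th power of this braid is the loop $\Psi(e^{it\vartheta_1},\dots,e^{it\vartheta_{r+1}})$ for $t\in[0,o]$. It comes from the fundamental group of the torus. This abelian group is generated by the loops which rotate $s_j,\dots,s_{r+1}$ together and fix the other coordinates. The $j$-th of these loops is the full twist of the subgroup fixing $e_1,\dots,e_{j-1}$. That subgroup is a standard parabolic subgroup $W_{I_j}$, since it is the stabiliser of a point in the closure of the fundamental chamber.

Hence $T_w^{\,o}$ is a product of integral powers of the commuting elements $T_{w_{I_j}}^2$. By a theorem of Springer \cite[Theorem 9.2.2]{GP}, the element $T_{w_I}^2$ acts on each simple module of $H_I$ by a power of $v$. So $w$ is monomial.
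\end{proof}

\section{Comparison of the two characteristics}\label{comparison}

We now compare $\cK_i^{\xi_0}$ and $\cK_i^{\xi}$, where $\xi_0=e^{i\pi/d}\in\C$ and $\xi=q^{1/2}\in k$.

A homomorphism $\cA\to\C$ sending $v$ to $\xi_0$ takes its values in the ring $\overline\Z$ of algebraic integers. Both $\xi_0$ and $\xi$ have order $2d$, which is prime to $\ell$. So there is a ring homomorphism $\mathrm{red}:\overline\Z\to k$ sending $\xi_0$ to $\xi$. We may then take
\begin{equation}\label{reduction}
r^\xi_{n,\si}=\mathrm{red}\circ r^{\xi_0}_{n,\si}.
\end{equation}
Note that $\mathrm{red}$ is injective on the roots of unity of order prime to $\ell$.

\begin{prop}\label{equal}
We have $\cK_i^{\xi_0}\subseteq\cK_i^\xi$ for all $i$. If $\ell$ does not divide $|W|$, these inclusions are equalities.
\end{prop}

\begin{proof}
The inclusions follow from \eqref{reduction}. Assume that $\ell\nmid|W|$ and that equality holds for $i$. Let $x\in\cK_{i+1}^\xi$. We work in case (O). By Theorem \ref{filtration}, we can write $x=\sum x_Y[Y]$, where the $Y$ are simple objects of $\cO_S$ with series $\pi_j$, $j\geq i$. We must show that $x_Y=0$ when $Y$ has series $\pi_i$.

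For $(J,\si)\in\pi_i$ and $g\in\End(Q_\si)$, set
\[ \kappa(g)=\sum_{Y\text{ with series }\pi_i}x_Y\tr(g\mid Y_\si). \]
We have $\kappa(g_1g_2)=\kappa(g_2g_1)$ for morphisms in opposite directions between two such objects $Q_\si$. By Lemma \ref{span}, it suffices to prove that $\kappa=0$.

By Lemmas \ref{mackey} and \ref{support}, the function $\kappa$ vanishes on $\Hom_u$ for $u\notin N_J$. It also vanishes on $[w,\ph]$ when $\ph$ is not bijective. So it remains to prove that $\kappa([w,\ph])=0$ when $w\in N_J$ fixes $\si$ and $\ph$ is bijective. We do this for all $(J,\si)\in\pi_i$ at once, by induction on the length of $w$ in $W^\fc$.

Suppose first that $w$ is monomial, of order $o$. By \eqref{roots}, the element $r^{\xi_0}_{w,\si}(x)$ is supported on roots of unity of order dividing $2do$. This number is prime to $\ell$, because $o$ divides $|W|$. Since $r^\xi_{w,\si}(x)=0$, we deduce from \eqref{reduction} that $r^{\xi_0}_{w,\si}(x)=0$. By \eqref{mur}, we get $\mu_{w,\si}(x)=0$. Summing the eigenvalues gives $\kappa(t_{w,\si})=0$. As $[w,\ph]$ acts as a multiple of $t_{w,\si}$, we obtain $\kappa([w,\ph])=0$.

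For general $w$, let $(J',w')$ be a cyclic shift of $(J,w)$, with $w=yz$ and $w'=zy$. Factor $\ph=\ph_1\ph_2$, where $\ph_1:P_{z\si}\to P_\si$ is a $z$-semilinear bijection and $\ph_2:P_\si\to P_{z\si}$ is a $y$-semilinear bijection. Since $T_w=T_yT_z$, we have $[w,\ph]=[z,\ph_1]\circ[y,\ph_2]$. Hence $\kappa([w,\ph])=\kappa(g)$, where
\[ g=[y,\ph_2]\circ[z,\ph_1]:\ 1\otimes p\longmapsto T_zT_y\otimes\ph_2\ph_1(p). \]
There are two possibilities.
\begin{itemize}
\item If $l(w')=l(w)$, then $g=[w',\ph_2\ph_1]$.
\item If $l(w')<l(w)$, then $T_zT_y$ is a linear combination of elements $T_u$ with $l(u)<l(w)$. So $g$ lies in the sum of the spaces $\Hom_u$ with $l(u)<l(w)$, and $\kappa(g)=0$ by induction.
\end{itemize}
Now follow the sequence of cyclic shifts given by Proposition \ref{monomial} for $W^\fc$. Either the length drops at some step, or we reach a monomial element without changing the value of $\kappa$. In both cases, $\kappa([w,\ph])=0$.
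\end{proof}

Theorem \ref{filtration}, Corollary \ref{labels} and Proposition \ref{equal} now give our main result.

\begin{thm}\label{main}
Let $G$ and $\ell$ satisfy \textup{(A)}, and let $\rho$ be a unipotent character of $G$.
\begin{itemize}
\item Suppose that $\ell\nmid|W|$. Then $S_\rho$ lies in the Harish-Chandra series of $(M_J,S_\si)$ if and only if $L_\rho$ lies in the series of $(J,L_\si)$. In particular, $S_\rho$ is cuspidal if and only if $L_\rho$ is finite-dimensional. Moreover, the classes of the cuspidal modules and those of the finite-dimensional modules span the same subgroup of $\Z\cU$.
\item In general, the series of $S_\rho$ is $\pi_i$, where $i$ is the largest index such that $\rho$ is the leading term of an element of $\cK_i^{\xi}$, for $\xi=q^{1/2}\in k$. If $L_\rho$ has series $\pi_j$, then $i\geq j$. In particular, $S_\rho$ is cuspidal whenever $L_\rho$ is finite-dimensional.
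\end{itemize}
\end{thm}

\begin{rem}
The hypothesis in the first assertion cannot simply be dropped. For $G=\mathrm{GL}_\ell(q)$ and $\ell\mid q-1$, the module $S_{\mathrm{St}}$ is cuspidal \cite{GHM1}. The Cherednik parameter is then an integer, so there is no finite-dimensional module.
\end{rem}

\begin{rem}
When $\ell\nmid|W|$, the theorem has two consequences which do not mention Cherednik algebras. The partition of $\cU$ into modular series depends on $q$ and $\ell$ only through $d$. Also, if $S_\rho$ lies in the series of $(M_J,S_\si)$, then $\rho$ and $\si$ lie over the same ordinary cuspidal pair.
\end{rem}

We end with two applications. Let $G=G_n$ be $\mathrm{Sp}_{2n}(q)$ or $\mathrm{SO}_{2n+1}(q)$, with $q$ odd, and suppose that $d$ is even. The ordinary series are indexed by the integers $t\geq0$ with $t^2+t\leq n$. The group $W^\fc$ has type $B_{n-t^2-t}$, with $L=2t+1$ on the special generator and $L=1$ on the others. Its specialised Hecke algebra is the Ariki-Koike algebra with $e=d$ and multicharge $(2t+1,d/2)$, in the notation of \cite{Ge1}.

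The simple objects of the corresponding categories $\cO$ are labelled by bipartitions. They carry an $\widehat{\mathfrak{sl}}_d$-crystal and an $\mathfrak{sl}_\infty$-crystal \cite{Sh,SV,Lo2}, both of which have explicit combinatorial descriptions \cite{Lo2,Ge2}. By \cite{SV,Lo2}, a simple object of depths $i$ and $j$ in these two crystals has a series whose parabolic subgroup is of type $B_{n-t^2-t-i-dj}\times(A_{d-1})^j$.

\begin{cor}
In this situation, suppose that $\ell>n$. Let $i$ and $j$ be the two depths of the bipartition labelling $\rho$. Then the Levi subgroup of the series of $S_\rho$ is
\[ G_{n-i-dj}\times\mathrm{GL}_d(q)^j\times\mathrm{GL}_1(q)^i. \]
In particular, $S_\rho$ is cuspidal if and only if its bipartition is a source of both crystals.
\end{cor}

The case $i=n-t^2-t$ is the one described by canonical basic sets \cite{GJ,CGG}.

For exceptional Coxeter groups and all parameters, Losev and Shelley-Abrahamson \cite{LS} counted the simple objects of $\cO$ with a given support. The other groups $W^\fc$ which occur for exceptional $G$ have type $A$ or $B$, and are covered by \cite{Wi,SV,Lo2}.

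\begin{cor}
Let $G$ be of exceptional type, assume \textup{(A)}, and suppose that $\ell\nmid|W|$. For $J\subseteq S$, the number of simple unipotent $kG$-modules whose series has Levi subgroup conjugate to $M_J$ is the sum, over the pairs $\fc=(J_0,\la)$ with $J_0\subseteq J$, of the numbers of simple objects of $\cO(W^\fc)$ with support of type $W^\fc_J$.
\end{cor}

In particular, the counts just cited give the number of cuspidal unipotent Brauer characters of $E_7(q)$ and $E_8(q)$, in good characteristic, for every $\ell\geq11$ prime to $q$.

\end{document}
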